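# Smooth branched coverings of spheres: all oriented 5-manifolds and all stably parallelizable manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed oriented 5-manifold is a simple branched covering of $S^5$ whose branch set is a smoothly embedded 3-manifold. In every dimension $n\ge2$, every closed stably parallelizable manifold is a simple branched covering of $S^n$ with smoothly embedded, framed branch set. Both results rest on a way of removing self-intersections of a branch set without changing the covering manifold.

## 1. Introduction

Manifolds and maps are smooth unless stated otherwise, and $M$ is always closed and connected. A *simple smooth covering* is a branched covering whose branch set is an embedded submanifold of codimension two and whose meridians act on the sheets by transpositions.

Alexander [Al] proved in 1920 that every closed oriented PL $n$-manifold is a branched covering of $S^n$. His branch set is a singular complex. Which manifolds can be obtained with a nonsingular branch set?

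**Previous results.**

* For $n=3$, all can, by Hilden, Hirsch and Montesinos [HHM].
* For $n=4$, all can. Piergallini [Pi] obtained branch surfaces with nodes. Iori and Piergallini [IP] removed the nodes in the PL category, proving a conjecture of Montesinos.
* Berstein and Edmonds [BE] found counterexamples starting in dimension 8, such as $\mathbb{HP}^2$.
* In general dimension, there are characteristic class obstructions and results up to cobordism [Br, BB, St, Na]. There are also special families of examples, such as Brieskorn manifolds and products of spheres.

To my knowledge, dimension 5 has been the first open case since [IP]; see [BP, §7] for a discussion from 2026. I also know of no earlier result covering all parallelizable manifolds of any dimension $n\ge5$. As I recall, that case is raised in Gromov's essay [Gr].

**Theorem A.** *Every closed connected oriented 5-manifold is a simple smooth covering of $S^5$.*

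**Theorem B.** *Let $n\ge2$. A closed connected $n$-manifold $M$ is stably parallelizable if and only if there is a simple smooth covering $M\to S^n$ whose ramification locus $R\subset M$ has a normal framing for which $[R]=0\in H^2(M;\mathbb Z)$.*

Theorem B applies to every compact connected Lie group and every homotopy sphere [KM] of dimension at least 2. It also applies to a finite cover of every closed hyperbolic manifold [Su]. I obtain no bound on the degrees, and I do not settle the problem for arbitrary manifolds of dimension 6 or 7.

**Method.** We work with framed branch loci and stabilization, as in Samperton's stable classification of framed branched covers of surfaces [Sa, §3]. He stabilizes with pairs of oppositely framed branch points. He uses surjectivity of the monodromy to route the handles of a cobordism so that they become standard. His "dilation" replaces one branch point by a cluster with the same total monodromy.

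Our construction has analogous steps in the normal planes of a branch set. A locus of high order is split into an oppositely framed pair, so that its crossings cancel algebraically. The pair has enough monodromy to route a cobordism that cancels the crossings and is trivial upstairs. Removing nodes in pairs by a cobordism of the branch surface is due to [IP]. The version here works for every ramification order, adds no sheets and preserves framings, so it can be iterated.

**Quoted results.** Besides standard differential topology and obstruction theory, we use the following.

* **(H)** [Hi, EM] Suppose $\dim V<\dim N$, or $\dim V=\dim N$ and $V$ has no closed component. Then regular homotopy classes of immersions $V\to N$ correspond bijectively to homotopy classes of bundle monomorphisms $TV\to TN$. This also holds relative to a given immersion on part of $V$, if the rest is built from handles of index less than $\dim N$.
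* **(LP)** [LP] Every diffeomorphism of the boundary of $\natural_g(S^1\times D^3)$ extends over it.
* **(I)** [Hi, Sm] Immersions of a connected surface in $\mathbb R^4$, standard outside a compact set, are classified up to regular homotopy by the twisted normal Euler number. For an immersion $S^3\to\mathbb R^6$, the Smale invariant in $\pi_3(SO(6)/SO(3))=\mathbb Z/2$ is the parity of the number of double points.
* **(P)** [KT] A Pin$^-$ structure on $X$ is a spin structure on $TX\oplus\det TX$, and $\Omega_3^{\mathrm{Pin}^-}=0$.
* **(W)** [MS, §19] On a closed oriented $n$-manifold, $\mathcal P^1x=p_1\smile x$ for all $x\in H^{n-4}(\,\cdot\,;\mathbb F_3)$.

## 2. Branched immersions

The map $z\mapsto z^m$ is equivariant for a homomorphism $O(2)\to O(2)$. So a Euclidean plane bundle $\nu$ has an associated plane bundle $\nu_m$ and a fibrewise power map $\mu_m:D(\nu)\to D(\nu_m)$.

A *branched immersion* is a map $f:W^n\to N^n$ with the following properties. It is an immersion outside a compact codimension two submanifold $R$, the *ramification locus*. Each component of $R$ has a tubular neighbourhood $D(\nu)$ on which
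$$f=\iota\circ\mu_m,\qquad \iota:D(\nu_m)\to N\ \text{an immersion}.$$
We call $m\ge 2$ the *order* of that component. If $W$ is closed, $N$ is connected, all orders are 2 and $f|_R$ is injective, then $f$ is a simple smooth covering.

A *piece* is a union $A$ of components of $R$, all of the same order, such that $f|_A$ is injective, together with a trivialization of $\nu|_A$. The images of different pieces may intersect.

We may perturb $\iota$ near the zero section to achieve transversality. We may also precompose $\iota$ with a compactly supported diffeomorphism fixing the zero section. By uniqueness of tubular neighbourhoods, this lets us replace the germ of $\iota$ by any tubular neighbourhood with the same normal identification.

**Product position.** Put $Q=D^2\times D^2$. Let $A,C$ be disjoint pieces of orders $a,c$ whose images meet transversally in $Y$. The two normal coordinates define a submersion to $\mathbb C^2$ near $Y$. After rescaling, they identify a neighbourhood of $Y$ with $Y\times Q$. Choose the two tubular projections to be the coordinate projections there. Then $W$ contains two disjoint copies of $Y\times Q$ on which $f$ is
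$$(y,z,w)\mapsto(y,z^a,w),\qquad (y,z,w)\mapsto(y,z,w^c).$$
We call $Y\times Q$ a *block*. This construction needs the normal trivializations only near $Y$.

**Splitting.** Call a branched covering $\phi:D^2\to D^2$ *$m$-rich* if:

* its critical points are interior, have order $m$, and have distinct images;
* its degree exceeds $m$;
* its monodromy group is $m$-transitive.

A simple covering $D^2\to D^2$ of degree at least 3 is 2-rich, since a transitive group generated by transpositions is the full symmetric group.

**Lemma 2.1.** *For $m\ge2$ there is an $m$-rich map $\phi$ with exactly two critical points that equals $z^{2m-1}$ outside an arbitrarily small disc.*

*Proof.* Take $m$-cycles $\sigma,\sigma'$ on $2m-1$ letters with exactly one letter in common. Their product is a $(2m-1)$-cycle. The corresponding covering of a disc has Euler characteristic $(2m-1)-2(m-1)=1$. It is therefore a disc, and it can be parametrized as required.

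The commutators $[\sigma^i,\sigma'^j]$, for $0<i,j<m$, are 3-cycles. Their supports contain the common letter and cover all letters, so they generate $A_{2m-1}$. This group is $m$-transitive for $m\ge3$. The case $m=2$ was noted above. ∎

To *split* a piece $A$ of order $2m-1$, replace $\iota(x,z^{2m-1})$ by $\iota(x,\phi(z))$. This replaces $A$ by two parallel copies, which together form a piece of order $m$. Conjugating the normal coordinate of one copy, in both source and target, gives the copies opposite coorientations. We always do this.

## 3. Cancelling crossings

**Lemma 3.1.** *Let $\phi,\psi$ be $m$-rich, with a coorientation chosen at each critical point. Suppose $\phi$ has exactly two critical points, oppositely cooriented. Then there are branched coverings $\Phi_1,\Phi_2:Q\to Q$ such that:*

1. *near $\partial Q$ they equal $\phi\times\mathrm{id}$ and $\mathrm{id}\times\psi$;*
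2. *their ramification surfaces have order $m$ and are mapped by embeddings with disjoint images;*
3. *the product normal framings near $\partial Q$ extend over these surfaces.*

*Proof.* Start with $\Phi_1=\phi\times\mathrm{id}$ and $\Phi_2=\mathrm{id}\times\psi$, and let $B_1,B_2$ be their oriented branch surfaces. The points of $B_1\cap B_2$ fall into pairs of opposite sign. We remove one such pair $p,q$. The operation keeps each $B_i$ oriented, embedded and of order $m$. It changes nothing near $\partial Q$ or near the other intersection points, so it can be repeated.

Loops in $D^2\times\{1\}$ and $\{1\}\times D^2$ realize the monodromy groups of $\phi$ and $\psi$ independently. These loops lie in $\partial Q$. Hence the following holds at every stage.

> $(*)$ Choose two points of $Q\setminus(B_1\cup B_2)$. For each $i=1,2$, choose an ordered $m$-tuple of distinct sheets of $\Phi_i$ over each point. Then some path between the points carries the first tuple to the second for both values of $i$.

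*Step 1: two new branch spheres and an arc.* Take small balls $Z_p,Z_q$ about $p,q$, and begin an arc $\alpha$ at a point of $\partial Z_p\setminus(B_1\cup B_2)$. For each $i$, number the sheets of $\Phi_i$ there so that the positive meridian of $B_i$ in $Z_p$ acts as $(0\,1\cdots m-1)$. There is at least one further sheet; number it $m$.

Choose small disjoint 3-discs $\Delta_1,\Delta_2$, each crossed once by the initial segment of $\alpha$. Cut the sheets $1,\dots,m$ of $\Phi_i$ along $\Delta_i$ and reglue them cyclically. This adds the sphere $\partial\Delta_i$, of order $m$, to the branch surface. Call the new total space $Q_i'$.

Over a ball around $\Delta_i$, we have replaced $m$ balls by a 4-sphere with $m$ holes. Thus
$$Q_i'\cong Q\,\#\,(m-1)(S^1\times S^3).$$
Its fundamental group is that of a graph with two vertices and edges $e_1,\dots,e_m$, one for each hole.

The lifts of the initial segment that start in sheets $(0,1,\dots,m-1)$ now end in sheets $(0,2,\dots,m)$. At a point of $\partial Z_q\setminus(B_1\cup B_2)$, write the cycle of the positive meridian of $B_i$ as $(0'\,1'\cdots(m-1)')$. By $(*)$ we can continue $\alpha$ to this point so that, in both coverings, the lift starting in sheet $j$ ends in sheet $j'$. We can take $\alpha$ embedded, with the continuation avoiding $\Delta_1,\Delta_2$ and the interiors of $Z_p,Z_q$.

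*Step 2: tubing.* Let $Z$ be the 4-ball formed by $Z_p$, $Z_q$ and a thin tube around $\alpha$. Its boundary meets $B_1\cup B_2$ in two Hopf links, separated by the side of the tube, with opposite linking numbers. Oriented Hopf links with labelled components are classified by their linking number. So we can write $Z=D^3\times I$, with $\partial D^3\times I$ the side of the tube, in such a way that
$$\partial (B_i\cap Z)=\partial(K_i\times I)$$
as oriented links, for one Hopf link $K_1\cup K_2\subset D^3$. Replace $B_i\cap Z$ by $K_i\times I$. This removes $p$ and $q$.

The preimage of $Z$ in $Q_i'$ has one ramified component $\widetilde Z$, which consists of two balls joined by $m$ one-handles. By the choice of $\alpha$, the meridians at the two ends of $K_i\times I$ act by the same $m$-cycle. So the covering of $\partial Z$ extends over the new branch surface. Upstairs, $\widetilde Z$ is replaced by $E\times I$, where $E$ is the $m$-fold cyclic covering of $D^3$ branched over the unknot $K_i$. Since $E$ is a 3-sphere with $m$ holes,
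$$E\times I\cong\natural_{m-1}(S^2\times D^2).$$

*Step 3: the total space is again $Q$.* The lift of $\alpha$ starting in sheet 0 crosses none of the edges $e_j$. For $1\le j\le m-1$, the lift starting in sheet $j$ traces $e_je_{j+1}^{-1}$. These $m-1$ elements form a free basis, so $\pi_1\widetilde Z\to\pi_1Q_i'$ is an isomorphism.

Now $\#_{m-1}(S^1\times S^3)$ is the double of $H=\natural_{m-1}(S^1\times D^3)$. After handle slides in $\widetilde Z$, its spine is homotopic to the spine of one half of this double. Homotopic graphs in a 4-manifold are isotopic. Therefore
$$Q_i'\setminus\operatorname{int}\widetilde Z\cong Q\,\#\,H$$
relative to a neighbourhood of $\partial Q$. By (LP), every gluing of $H$ to $\natural_{m-1}(S^2\times D^2)$ gives $S^4$. So the new total space is diffeomorphic to $Q$ relative to a neighbourhood of $\partial Q$.

Removing all pairs gives (1) and (2). Here the smooth structure along each ramification surface is defined by a tubular neighbourhood of the branch surface that extends the product one near $\partial Q$. Thus the maps have the normal form of §2.

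For (3), each component of a ramification surface is an oriented surface in the 4-ball. Its relative normal Euler number is the linking number of its boundary with the framed push-off. The boundary circles and their push-offs bound disjoint parallel coordinate discs, so this number is zero. Hence the framing extends. ∎

**Theorem C.** *Let $f:M^n\to N^n$ be a branched immersion with $N$ connected, and let $k\ge1$. Suppose its ramification locus is a disjoint union of at most $2^k$ pieces of order $2^k+1$. Then $f$ is homotopic to a simple smooth covering whose ramification locus is framed and represents $0\in H^2(M;\mathbb Z)$.*

*Proof.* Add empty pieces to make exactly $2^k$, and group the pieces in pairs. Put $m=2^{k-1}+1$, so that each piece has order $2m-1$.

Consider one pair $A,C$. Make their images transverse and put them in product position along $Y=f(A)\cap f(C)$. Split both, within tubes so thin that their images meet only in the interior of the block. On the two copies of $Y\times Q$ in $M$, the map is now
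$$\mathrm{id}_Y\times(\phi\times\mathrm{id})\quad\text{and}\quad\mathrm{id}_Y\times(\mathrm{id}\times\phi).$$
Replace these by $\mathrm{id}_Y\times\Phi_1$ and $\mathrm{id}_Y\times\Phi_2$ from Lemma 3.1. The ramification locus arising from $A\cup C$ is now framed and mapped injectively. It is a single piece of order $m$.

Its cohomology class was zero after splitting, because the parallel copies have opposite coorientations. The replacement preserves this class, since $H^2(Q,\partial Q)=0$. Both operations preserve the homotopy class of $f$, since $D^2$ and $Q$ are convex.

The map changes only in a small neighbourhood of $A\cup C$ in the source, so the other pieces are unaffected. After treating every pair, we have $2^{k-1}$ pieces of order $2^{k-1}+1$. After $k$ rounds we have one piece of order 2. ∎

## 4. Proof of Theorem B

To apply Theorem C, we must fix the number of pieces before choosing their order.

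**Stabilization.** Let $f:W\to S^n$ be a branched immersion. Let $\Delta\subset\operatorname{int}W$ be an $(n-1)$-disc with a small ball neighbourhood $U$ that is embedded by $f$. Cut $W$ along $\Delta$, cut $m-1$ copies of $S^n$ along $f(\Delta)$, and reglue cyclically. This adds the sphere $\partial\Delta$ to the ramification locus, as a piece of order $m$.

The source is unchanged up to a diffeomorphism that is the identity outside $U$. To see this, let $\widetilde S\cong S^n$ be the $m$-fold cyclic covering of $S^n$ branched over the unknot $f(\partial\Delta)$. The ball $U$ has been replaced by the complement in $\widetilde S$ of one lift of the ball $S^n\setminus\operatorname{int}f(U)$. By the disc theorem, this lift extends to a diffeomorphism $S^n\to\widetilde S$.

**Lemma 4.1.** *Let $W$ be a compact $n$-manifold with boundary $X$ and collar $X\times(-1,0]$. Let $h_0,h_1:X\times(-1,1)\to S^n$ be regularly homotopic immersions, and let $\varepsilon>0$. Then there is an integer $r$ with the following property.*

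*For every $m\ge2$, any branched immersion $W\to S^n$ equal to $h_0$ near $X$ can be changed, away from its ramification locus, to one equal to $h_1$ near $X$. The change adds $r$ ramification spheres. Each is a piece of order $m$ whose image has diameter less than $\varepsilon$.*

*Proof.* A *box* for an immersion $h:X\times(-1,1)\to S^n$ is a set $D\times[-\delta,\delta]$, with $D\subset X$ a closed $(n-1)$-disc, which $h$ embeds with image of diameter less than $\varepsilon$. Consider the equivalence relation generated by two reversible moves:

(a) replace $h$ by an immersion with the same germ along $X\times0$;

(b) replace $h$ by $h\chi$, where $\chi$ is a diffeomorphism compactly supported in the interior of a box.

The equivalence classes are open in the weak $C^\infty$ topology. Indeed, cover $X\times0$ by the interiors of finitely many boxes for $h$. Take a subordinate partition of unity $\rho_1,\dots,\rho_l$ near $X\times0$. If $h'$ is close to $h$, then $h'=h\circ\exp v$ near $X\times0$, for a small vector field $v$ supported where $\sum\rho_i=1$. Put
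$$\chi_i=\exp((\rho_1+\dots+\rho_i)v),\qquad \chi_0=\mathrm{id}.$$
The boxes remain boxes for each $h\chi_i$, and $\chi_{i-1}^{-1}\chi_i$ is supported in the $i$-th box. So $h'$ is equivalent to $h$.

It follows that $h_0$ and $h_1$ are joined by finitely many moves. Let $r$ be the number of moves of type (b). Moves of type (a) require no change. It remains to realize a move of type (b) by one stabilization of order $m$.

Suppose $f=h$ on $X\times[-2t,0]$, with $0<t<\delta$. Extend $f$ by $h$ over the exterior collar $X\times[0,1)$. Stabilize along $D\times\{-t\}$, and call the result $f_1$.

The open box $O=\operatorname{int}D\times(-\delta,\delta)$ has an embedding $j$ into the new source with $f_1j=h$. Above level $-t$, the map $j$ is the inclusion. Below that level, it continues into the new copy of $S^n$ glued to the upper side of the cut. This is well defined because $h$ is injective on the box. The image $j(O)$ misses the ramification locus.

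Extend $j\chi j^{-1}$ by the identity to a diffeomorphism $\hat\chi$. Then $f_1\hat\chi$ equals $f_1$ near the ramification locus and equals $h\chi$ near $X\times0$. Discard the exterior collar. ∎

For a rank $n$ bundle $\xi$, a trivialization of $\xi\oplus\mathbb R$ is the same, up to homotopy, as a fibrewise isomorphism $\xi\to TS^n$. The image of the summand $\mathbb R$ specifies the point of $S^n$.

*Proof of Theorem B.* Suppose $M$ is stably parallelizable. Then $TM\oplus\mathbb R$ is trivial, so there is a fibrewise isomorphism $F:TM\to TS^n$. Write $M=W\cup D^n$. By (H), open neighbourhoods of $W$ and $D^n$ have immersions in $S^n$ with derivatives homotopic to $F$. Their restrictions to the common collar are regularly homotopic, again by (H).

Take $r$ from Lemma 4.1 and choose $k\ge1$ with $2^k\ge r$. Apply the lemma with $m=2^k+1$ and glue in the immersion of $D^n$. The resulting map $M\to S^n$ satisfies the hypothesis of Theorem C.

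The converse is the standard difference bundle calculation (cf. [BB]). Let $L$ be the complex line bundle with a section $s$ vanishing transversally on $R$. Near $R$, the derivative $df$ is the identity in the tangential directions and multiplication by $2z$ in the normal direction. It therefore has the same difference class as $s:L\to L^2$. Hence
$$[TM]-[f^*TS^n]=[L]-[L^2]\quad\text{in }KO(M).$$
If $[R]=0$, then $L$ is trivial and $TM$ is stably trivial. ∎

## 5. Formal coverings of 5-manifolds

Let $R$ be a codimension two submanifold of a manifold $W$, with normal bundle $\nu$, and put $\eta=\nu_2$. Define a bundle $T_R$ on $W$ by gluing $TW|_{W\setminus R}$ to $\mu_2^*TD(\eta)$ using $d\mu_2$. Then $T_R|_R=TR\oplus\eta$. If $f$ is simply ramified along $R$, then $T_R$ is the pullback under $f$ of the tangent bundle of the target.

From now on $M$ is an oriented 5-manifold. A *formal covering* of $M$ is a closed 3-dimensional submanifold $R$ together with a trivialization $F$ of $T_R\oplus\mathbb R$.

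By (H), $F|_R$ determines a regular homotopy class of immersions $\iota:D(\eta)\to S^5$. After a homotopy, $F$ is given by $d\iota$ over $D(\nu)$. Call $(R,F)$ *embedded* if $g=\iota|_R$ is regularly homotopic to an embedding. In this section we construct an embedded formal covering.

**Lemma 5.1.** *$M$ has a formal covering.*

*Proof.* For the universal plane bundle $\nu$, the fibre derivative of $\mu_2$ is an isomorphism $\nu\to\nu_2$ over the unit circle bundle. Its difference class defines a map $\theta:MO(2)\to BSO$ (cf. [BB]). If $u:M\to MO(2)$ is transverse to the zero section with preimage $R$, then $u^*\theta=[TM]-[T_R]$. So it suffices to lift the stable tangent bundle of $M$ through $\theta$.

Both spaces are simply connected and of finite type. Restriction to the zero section identifies $\widetilde H^*(MO(2);\mathbb F_2)$ with the ideal $(w_2)\subset\mathbb F_2[w_1,w_2]$. For real line bundles, $(\ell\oplus\ell')_2=\mathbb R\oplus\ell\ell'$. Thus $w(\nu_2)=1+w_1$, and
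$$w(\theta)=\frac{1+w_1+w_2}{1+w_1},\qquad w_i(\theta)=w_2w_1^{i-2}\quad(i\ge2).\tag{1}$$
So $\theta^*$ sends $w_2,\ w_3,\ w_2^2,\ w_4,\ w_2w_3,\ w_5$ to
$$w_2,\quad w_2w_1,\quad w_2^2,\quad w_2w_1^2,\quad w_2^2w_1,\quad w_2w_1^3.$$
It is an isomorphism through degree 5, and $\theta$ is 2-locally 5-connected.

With coefficients in $\mathbb Z[\frac12]$, the reduced cohomology of $MO(2)$ is the ideal $(p_1)\subset\mathbb Z[\frac12][p_1]$, and $p_1(\theta)=p_1-4p_1=-3p_1$. Away from 2, both spaces are therefore 3-connected, with $\pi_4=\mathbb Z[\frac12]$ and $\pi_5=0$. On $\pi_4$, the map $\theta$ is multiplication by $-3$.

Hence $\pi_i(BSO,MO(2))=0$ for $i\le5$, except that $\pi_4=\mathbb Z/3$. The only obstruction to lifting is pulled back from $H^4(BSO;\mathbb F_3)$, so it is a multiple of $p_1(M)$ mod 3. Since $\mathcal P^1$ vanishes on $H^1$, (W) and Poincaré duality give $p_1(M)\equiv0 \pmod 3$. ∎

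### A parity invariant

For an immersion $g$ of a closed 3-manifold in $S^5$, let $\tau(g)\in\mathbb Z/2$ be the number of double points of a generic perturbation of $g$ in $\mathbb R^6$. This is a regular homotopy invariant and is additive under disjoint union. In particular, it defines $\tau(R,F)$. We need two further properties.

**(T1)** Twisting the trivialization over a 3-ball by an odd element of $\pi_3SO(6)=\mathbb Z$ changes $\tau$. This follows from (I), since $\pi_3SO(6)\to\pi_3(SO(6)/SO(3))$ is onto.

**(T2)** A cobordism $V\subset M\times I$ from $R$ to $R'$ turns $(R,F)$ into a formal covering $(R',F')$ with the same $\tau$. Indeed, $F$ extends to a trivialization of $T_V$. By (H), this gives an immersion $V\to\mathbb R^6\times I$ extending the immersions at both ends. Its generic double point set is a compact 1-manifold.

Formal coverings of $M$ and of $S^5$ have a connected sum, because any two oriented trivializations over a ball are homotopic. The sum is a formal covering of $M$, and $\tau$ adds.

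Let $P_\pm\subset\operatorname{int}D^4$ be the standard projective planes, with normal Euler numbers $\pm2$.

**Lemma 5.2.** *$S^5$ has a formal covering with $\tau=1$.*

*Proof.* In $S^5=\partial(D^2\times D^4)$ take
$$R_1=(S^1\times P_+)\sqcup(0\times S^3).$$
Then $T_{R_1}\oplus\mathbb R$ is the restriction of the product bundle $T_{\{0\}}\times T_{P_+}$ on $D^2\times D^4$. Trivialize each factor, compatibly with the orientations.

Over $\partial D^4$, the trivialization of $T_{P_+}$ differs from the standard one by a stably odd element of $\pi_3SO$. This is because, by (1), the corresponding bundle on $S^4$ has $w_4=w_1^2[P_+]\ne0$. By (T1), the component $0\times S^3$ contributes 1 to $\tau$.

On $S^1\times P_+$, the monomorphism to $\mathbb R^2\times\mathbb R^4$ is a product. The associated immersion therefore factors as
$$S^1\times P_+\xrightarrow{\ \mathrm{id}\times j\ }S^1\times D^5\longrightarrow\mathbb R^6,$$
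where $j$ and the second map are immersions. By general position and shrinking, both are regularly homotopic to embeddings. So this component contributes 0. ∎

**Lemma 5.3.** *Let $X$ be a closed connected nonorientable 3-manifold.*

(a) *$X$ embeds in $S^5$ with a nowhere zero normal field.*

(b) *An immersion $g:X\to S^5$ with a nowhere zero normal field and $\tau(g)=0$ is regularly homotopic to an embedding.*

*Proof.* Since $w_2=w_1^2$ on a 3-manifold, $X$ has a Pin$^-$ structure. In case (b), the normal bundle is $\det TX\oplus\mathbb R$, and we use the structure induced by $g$. By (P), $X$ bounds a connected Pin$^-$ manifold $V$.

Build $V$ on $X\times I$ without 0-handles. Close the core of each 1-handle to an orientation-preserving circle by an arc in $X$. This is possible because $X$ is connected and nonorientable. Surgery on these circles, with framings compatible with the Pin$^-$ structure, trades the 1-handles for 2-handles. Dually, $V$ now has a 2-dimensional spine.

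The disc bundle of $\det TV$ is a spin 5-manifold with the same spine. By (H), it has an immersion in $\mathbb R^5$ inducing its spin structure. By general position the immersion can be made injective on the spine, and shrinking towards the spine makes it an embedding. Its restriction $g'$ to $X$ proves (a).

In case (b), the immersions $g$ and $g'$ give trivializations of $TX\oplus\det TX\oplus\mathbb R^2$ that induce the same spin structure. They therefore differ by an element of
$$[X,\mathrm{Spin}(6)]=H^3(X;\mathbb Z)=\mathbb Z/2.$$
The nonzero element changes $\tau$, by (T1). Since $\tau(g)=\tau(g')=0$, the trivializations are homotopic. Now apply (H). ∎

**Proposition 5.4.** *$M$ has an embedded formal covering.*

*Proof.* *Step 1: preparation.* Embed $\mathbb{RP}^2\times S^1$ in $S^5$ by Lemma 5.3(a). It underlies a formal covering of $S^5$, because $\pi_4SO(6)=0$. Add this to a formal covering of $M$. If necessary, also add the formal covering of Lemma 5.2 to make $\tau=0$. Join the components by tubes, using (T2).

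We now have $(R,F)$ with $R$ connected and $\tau=0$. Moreover, $R$ contains a nonseparating two-sided projective plane $P$, and $\nu$ has a nowhere zero section over a neighbourhood $P\times I$.

*Step 2: concentrating the Euler class.* Since $M$ is oriented, the twisted Euler class of $\nu$ is Poincaré dual to some $e\in H_1(R;\mathbb Z)$. This class is represented in the connected set $R\setminus(P\times I)$. So is the class of a projective line $\lambda\subset P$, which is an orientation-reversing loop. Hence one of $e$ and $e-[\lambda]$ is represented by an orientation-preserving knot $\gamma$ disjoint from $P\times I$. We take $g$ generic and $\gamma$ disjoint from its double locus.

Every link representing the dual Euler class is the zero set of a transverse section. So $\nu$ has a transverse section $\tilde s$ with zero set $\gamma$ or $\gamma\sqcup\lambda$. Put $s=\mu_2\tilde s$, a section of $\eta$. In the second case, the obstruction to removing the zeros of $s$ within $P\times I$ is $2[\lambda]=0\in H_1(P\times I;\mathbb Z)$. Thus in both cases we may assume that $s$ vanishes only on $\gamma$.

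Trivialize $\nu$ near $\gamma$, and use $u=\tilde s$ as a coordinate normal to $\gamma$ in $R$. Near $\gamma$, both $D(\nu)$ and $D(\eta)$ then have coordinates in $\gamma\times\mathbb C^2$, with
$$R=\gamma\times\Pi,\qquad \Pi=\mathbb C\times0,\qquad \mu_2(x,u,z)=(x,u,z^2),\qquad s=u^2.$$

*Step 3: an auxiliary immersion.* Inside $D(\eta)$, replace $\gamma\times\Pi$ by $\gamma\times(\Pi\#P_-)$, using a small summand at the origin. Call the result $R^\flat$. On $\Pi\#P_-$, the section $u^2$ has relative Euler number $2-2=0$. So $R^\flat$ has a nowhere zero normal field.

The double locus is unchanged, so $\tau(\iota|_{R^\flat})=0$. By Lemma 5.3(b), $\iota|_{R^\flat}$ is regularly homotopic to an embedding. The same then holds for $\iota$ on a thin tubular neighbourhood of $R^\flat$.

Within that neighbourhood, add a small summand $P_+$ along a parallel copy of $\gamma$. We obtain a submanifold $R''\subset D(\eta)$ with cross-section $\Pi\#P_-\#P_+$, such that $\iota|_{R''}$ is regularly homotopic to an embedding.

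*Step 4: realizing this immersion by a formal covering.* Let $\Sigma\subset\mathbb C^2$ be $\Pi$ with a small nonorientable tube attached. It is the connected sum of a plane and a Klein bottle. It is ambiently cobordant to $\Pi$ with compact support, so its normal Euler number is 0. Inside $M$, replace $\gamma\times\Pi$ by $\gamma\times\Sigma$, obtaining $R'$.

The map $(u,z)\mapsto(u,z^2)$ gives a bundle map $T_\Pi\to T\mathbb C^2$. Extend it over the cobordism. This gives a fibrewise isomorphism
$$T_\Sigma\oplus\mathbb R\to T\mathbb C^2\oplus\mathbb R$$
that is unchanged outside a compact set. Take its product with $\gamma$ and compose with $d\iota$. Together with $F$ elsewhere, this defines a formal covering $(R',F')$.

Since $SO(5)/SO(4)=S^4$, the summand $\mathbb R$ can be split off over the surface $\Sigma$. By (H), the immersion associated to $F'$ is therefore $\iota\circ(\mathrm{id}_\gamma\times j)$ near $\gamma$ and $g$ elsewhere. Here $j:\Sigma\to\mathbb C^2$ is an immersion, standard outside a compact set, with normal bundle $\nu(\Sigma)_2$. Its normal Euler number is $2\cdot0=0$.

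By (I), $j$ is regularly homotopic with compact support to an embedding onto $\Pi\#P_-\#P_+$. So the immersion associated to $F'$ is regularly homotopic to $\iota|_{R''}$, and hence to an embedding. ∎

## 6. Proof of Theorem A

Let $(R,F)$ be an embedded formal covering. After a homotopy, $F=d\iota$ over $D(\nu)$ for an embedding $\iota:D(\eta)\to S^5$. The locus $R$ has order 2 and need not be framed, so it cannot be split. Instead, we supply the monodromy needed for Lemma 3.1 by stabilizing alongside $R$.

**Step 1: disjoint local sections.** There are finitely many closed 3-balls $\beta_j\subset R$, whose interiors cover $R$, and unit sections $s_j$ of $\eta|_{\beta_j}$ with pairwise disjoint graphs.

To see this, cover $R$ by finitely many compact sets lying in trivializing charts, and treat these sets in turn. Over a point $x$ of the current set, the sections already chosen occupy finitely many points of the unit circle. So they miss $\beta_x\times J_x$ for some ball $\beta_x$ about $x$ and some arc $J_x$. Cover the current set by the interiors of finitely many $\beta_x$. Over these balls, take constant sections with pairwise distinct values in the arcs $J_x$.

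Choose $\varepsilon>0$ so that every subset of $\iota(R)$ of diameter less than $\varepsilon$ lies in some $\iota(\operatorname{int}\beta_j)$.

**Step 2: a branched immersion.** Write $M=W\cup D^5$, with $D(\nu)\subset\operatorname{int}W$. Since $M\setminus R$ is connected, $W$ is obtained from $D(\nu)$ by attaching handles of index at most 4. By (H), $\iota\mu_2$ extends over a neighbourhood of $W$ to a map that is an immersion off $R$, with derivative homotopic to $F$.

Immerse $D^5$ and apply Lemma 4.1 with $m=3$, as in the proof of Theorem B. We obtain a branched immersion $f:M\to S^5$. It is ramified along $R$ and along pieces $A_1,\dots,A_r$ of order 3, whose images have diameter less than $\varepsilon$.

Put these images in general position with each other and with $f(R)$. In dimension 5 they meet in disjoint circles, and there are no triple points.

**Step 3: the crossings with $R$.** Each circle $Y\subset f(R)\cap f(A_i)$ lies in some $f(\operatorname{int}\beta_j)$. Trivialize $\nu$ over $\beta_j$ so that $s_j=1$ in the induced trivialization of $\eta$. Arrange product position along $Y$, with $w$ the normal coordinate of $f(R)$. Take the resulting blocks small and pairwise disjoint.

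For small $\rho>0$, the 4-discs
$$\{\,t\,s_j(x):x\in\beta_j,\ \rho\le t\le2\rho\,\}\subset D(\eta)$$
are disjoint from each other and from the zero section. Round their corners very close to $\partial\beta_j$. Choose a lift $\Delta_j\subset D(\nu)$ of each disc, and stabilize with order 3 along every $\Delta_j$.

In the block of a circle $Y$ assigned to $\beta_j$, the disc $f(\Delta_j)$ appears as $Y\times D^2\times[\rho,2\rho]$. Choose a thin disc neighbourhood $\Omega$ of $[0,\rho]$ in the $w$-plane, not containing $2\rho$. By compactness, we can arrange that $Y\times D^2\times\Omega$ misses all other discs $f(\Delta_{j'})$. Replace the block by this smaller one.

Over it, the part of $f$ containing $R$ has the form $\mathrm{id}\times\mathrm{id}\times\psi_0$. Here $\psi_0$ is a connected covering of $\Omega$ of degree 4, with one critical point of order 2 and one of order 3. Its source has Euler characteristic $4-1-2=1$, so it is a disc.

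**Step 4: removing all crossings.** Put the images of the new spheres $\partial\Delta_j$ in general position, by a small perturbation outside the blocks already chosen. They remain disjoint from $f(R)$. Every double circle not yet in a block is an intersection of two pieces of order 3. Give each such circle a small block of its own. Then split all pieces of order 3 within sufficiently thin tubes.

All ramification now has order 2. All self-intersections of the branch set lie in pairwise disjoint blocks $S^1\times Q$. Over each block, the ramified part of $f$ consists of exactly two maps,
$$\mathrm{id}\times(\phi\times\mathrm{id})\quad\text{and}\quad\mathrm{id}\times(\mathrm{id}\times\psi).$$
Here $\phi$ and $\psi$ are simple coverings of a disc by a disc. The map $\phi$ has degree 3 and two critical points, and $\psi$ has degree 3 or 4. Both are 2-rich.

Apply Lemma 3.1 in each block. The resulting map $M\to S^5$ has order 2 along its ramification locus and is injective there. It is a simple smooth covering. ∎
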